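\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SH}{\widehat{SH^*}}
\newcommand{\SC}{\widehat{SC^*}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title{Completed symplectic cohomology and tropical geometry}
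\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Consider a free Hamiltonian torus action, with proper moment map, on an open subset of an arbitrary closed symplectic manifold. We prove that the levels with non-zero action-completed symplectic cohomology form a tropical variety. In particular, the heavy regular fibres of any Lagrangian torus fibration form a balanced rational polyhedral complex. We give a normal form for completed symplectic cohomology near any Lagrangian torus, with no unobstructedness assumption. For monotone tori we prove that non-vanishing is equivalent to the non-vanishing of Lagrangian Floer cohomology.
\end{abstract}
\tableofcontents

\section{Introduction}

In this paper we determine the shape of the set on which action-completed symplectic cohomology is non-zero, in any family of circle bundles or Lagrangian tori. Mirror symmetry predicts that this set is the tropicalization of the critical locus of a superpotential. For a general symplectic manifold neither a mirror nor a superpotential is available. We show that the set is a tropical variety nonetheless.

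The prediction was made explicit by Venkatesh \cite{Ve1}. She defined the completed symplectic cohomology of a Liouville cobordism, which for a trivial cobordism is a version of Rabinowitz Floer homology. For annulus bundles in $\cO(-1)\to\CC P^1$ she found that it is non-zero exactly when the annulus contains one critical radius. She proved that it is non-zero whenever the cobordism contains a monotone Lagrangian with non-zero Floer cohomology, and she predicted that it vanishes exactly when the mirror domain misses the critical locus. Critical radii have since been found in other negative line bundles \cite{Ve2,AK} and around symplectic hyperplane sections of monotone manifolds \cite{JK}. These computations rely on an explicit description of the ambient manifold.

We use the version of the theory due to Groman \cite{Gr1} and Varolgunes \cite{Va}. It assigns an algebra $\SH(K)$ over the complex Novikov field $\Lambda$ to each compact subset $K$ of a closed symplectic manifold $(M^{2n},\omega)$. By Mak--Sun--Varolgunes \cite{MSV}, $\SH(K)\neq0$ if and only if $K$ is heavy in the sense of Entov--Polterovich \cite{EP}. Heavy sets are stably non-displaceable.

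For a closed algebraic subset $Y\subset(\CC^*)^k$, let $\trop(Y)\subset\RR^k$ be the set of valuations of its $\Lambda$-points.

\begin{thm}\label{thm:main}
Let $M$ be a closed symplectic manifold. Let $U\subset M$ be an open set with a free Hamiltonian action of a torus $\TT^k$, whose moment map $\mu:U\to\Delta$ is a proper map to an open set $\Delta\subset\RR^k$. Put
\[
S=\bigl\{p\in\Delta \;\big|\; \SH(\mu^{-1}(p))\neq0\bigr\}.
\]
For every $p\in\Delta$ there is a closed algebraic subset $Y\subset(\CC^*)^k$, possibly empty, such that
\[
S=p+\trop(Y)\qquad\text{near }p.
\]
For a compact set $K\subset\Delta$, we have $\SH(\mu^{-1}(K))\neq0$ if and only if $K$ meets $S$.
\end{thm}

Nothing is assumed about $M\setminus U$. In particular the action need not extend to $M$.

\begin{cor}\label{cor}
In the setting of Theorem \ref{thm:main}, let $\Delta$ be connected.
\begin{enumerate}
\item Near each point, the set $S$ of heavy levels is a finite union of balanced rational polyhedral fans.
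\item Either $S=\Delta$, or $S$ has codimension at least one.
\item Every compact connected component of $S$ is a point.
\item If $k=1$, either every level is heavy or the heavy levels are discrete.
\end{enumerate}
\end{cor}

The case $k=1$ includes the collar of any contact-type hypersurface whose Reeb flow is a free circle action, and the neck of any symplectic sum. Thus isolated critical radii are a general phenomenon: if completed Rabinowitz Floer cohomology vanishes at one radius, it vanishes at all but a discrete set of radii. The case $k=n$ covers the regular locus of any Lagrangian torus fibration, in action coordinates. There, a single displaceable regular fibre forces almost every fibre in its component of the regular locus to be non-heavy. The coefficients matter: over $\ZZ$, Jo--Kang \cite{JK} find necks in which the heavy radii form a half-open interval.

When $k=n$ we can describe the cohomology itself. A \emph{box} is a product of closed intervals, which may be points. For a box $Q\subset\RR^k$, let $\cO(Q)$ be the algebra of analytic functions on the affinoid domain $\val^{-1}(Q)\subset(\Lambda^*)^k$.

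\begin{thm}\label{thm:normal}
Let $L$ be any Lagrangian torus in a closed symplectic manifold, and let $\mu$ be the projection of a Weinstein neighbourhood of $L$ to $H^1(L;\RR)=\RR^n$. There are a box $P$ containing $0$ in its interior and a continuous odd derivation $\partial$ of $\cO(P)\otimes\ext[\xi_1,\dots,\xi_n]$, with $\partial^2=0$, such that
\[
\SH(\mu^{-1}(Q))\cong H^*\bigl(\cO(Q)\otimes\ext[\xi_1,\dots,\xi_n],\ \partial\bigr)
\]
for all boxes $Q\subset P$. These are isomorphisms of $\ZZ/2$-graded algebras, compatible with restriction. Let $Z\subset\val^{-1}(P)$ be the common zero set of the functions $f_i=(\partial\xi_i)|_{\xi=0}$. Then $\SH(\mu^{-1}(Q))\neq0$ if and only if $Z$ meets $\val^{-1}(Q)$.
\end{thm}

So an analytic space playing the role of the mirror critical locus exists even if $L$ is obstructed. In the monotone case we identify the tropical variety, and obtain a converse, for tori, to the non-vanishing theorem of \cite{Ve1}.

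\begin{thm}\label{thm:monotone}
Let $L$ be a monotone Lagrangian torus in a closed monotone symplectic manifold, with disc potential $W:(\CC^*)^n\to\CC$. For all sufficiently small $p\in\RR^n$, the following conditions on $L_p=\mu^{-1}(p)$ are equivalent:
\begin{enumerate}
\item $\SH(L_p)\neq0$, that is, $L_p$ is heavy;
\item $HF^*(L_p,\gamma)\neq0$ for some rank one local system $\gamma$ with holonomy of valuation zero;
\item $p\in\trop(\Crit W)$.
\end{enumerate}
In particular, $L$ is heavy if and only if $W$ has a critical point.
\end{thm}

The new implication here is $(1)\Rightarrow(2)$. The others are known; see \cite{BC2,FOOO,Ve1}.

The work closest to ours is the closed-string reconstruction of SYZ mirrors by Groman--Varolgunes \cite{GV} and Groman \cite{Gr2,Gr3}. It treats Maslov-zero fibrations in Calabi--Yau manifolds when a locality spectral sequence collapses, which corresponds to $\partial=0$ in Theorem \ref{thm:normal}. Our subject is the differential. We share two devices with \cite{Gr3}: a rotating frame, which goes back to Seidel \cite{Se}, and boxes that are small compared with the energy $\hbar$ needed to leave a chart.

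The difficulty in Theorem \ref{thm:main} is that a local action defines Seidel elements only modulo $T^\hbar$. They need not lift to cocycles, so $\SH$ need not be a module over the functions on the mirror torus, and there is no coherent sheaf whose support one could take. We pass to a strictly commutative model for the cochains, using \cite{AGV} and the formality of the little discs operad. There the failure of the Seidel elements to be closed can be absorbed into a $\mathcal{D}$-module on the mirror torus, and we show that the support of this $\mathcal{D}$-module is tropical.

\subsection*{Outline}
Section \ref{sec:cochains} recalls the facts we use from Floer theory and builds the commutative model. Section \ref{sec:low} computes the theory below the energy $\hbar$. Section \ref{sec:trop} proves Theorem \ref{thm:main} and Corollary \ref{cor}. Section \ref{sec:tori} proves Theorems \ref{thm:normal} and \ref{thm:monotone}. Section \ref{sec:pred} records what mirror symmetry predicts beyond these results.

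\section{Completed Floer cochains}\label{sec:cochains}

\subsection{Symplectic cohomology with support}

Let $\Lambda$ be the field of series $\sum c_jT^{\lambda_j}$ with $c_j\in\CC$ and real $\lambda_j\to\infty$. It is algebraically closed. Let $\val$ be its valuation and $\Lambda_0$ its valuation ring. All complexes are $\ZZ/2$-graded. A complex of $\Lambda_0$-modules is called \emph{complete} if it is torsion-free and $T$-adically complete.

For a non-degenerate Hamiltonian $H$, the complex $CF^*(H)$ is generated over $\Lambda_0$ by all one-periodic orbits. Solutions are weighted by $T$ raised to their topological energy. There are continuation maps $CF^*(H)\to CF^*(H')$ for $H\le H'$, and for $H'=H+c$ the map is $T^c$ times the identity. The complex $\SC(K)$ is the completed homotopy colimit of $CF^*(H)$ over the Hamiltonians that are negative on $K$, and $\SH(K)=H^*(\SC(K))\otimes\Lambda$. For $\tau>0$,
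\[
H^*\bigl(\SC(K)/T^\tau\bigr)=\varinjlim_{H|_K<0}HF^*(H;\Lambda_0/T^\tau).
\]
We use the following results.
\begin{enumerate}
\item[(F1)] \cite[\S\S1.3--1.4]{AGV} The complex $\SC(K)$ has a complete model carrying an action of a dg operad quasi-isomorphic to the chains on the framed little discs operad. Restriction maps are strictly functorial and strictly compatible with the action. The induced product is the pair-of-pants product.
\item[(F2)] \cite{TV} For $\delta>0$ there is a cocycle in $\SC(M)$ representing $T^\delta$ times the unit. Multiplication by its restriction to $K$ induces multiplication by $T^\delta$, on cohomology and on cohomology modulo $T^\tau$. Restriction maps on $\SH$ are unital.
\item[(F3)] \cite{MSV} A compact set $K$ is heavy if and only if $\SH(K)\neq0$. A decreasing intersection of compact heavy sets is heavy. A finite union of Poisson commuting non-heavy sets is not heavy.
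\end{enumerate}

\begin{remark}
For general $M$ these results rest on virtual counts; for monotone or Calabi--Yau $M$ classical transversality suffices. The moduli spaces that we inspect in Section \ref{sec:low} have energy below the bubbling threshold and are regular for generic data. Their virtual counts are therefore ordinary counts.
\end{remark}

\subsection{A commutative model}

\begin{lemma}\label{lem:comm}
There are complete, strictly commutative, non-unital dg algebras $\cC(K)$, strictly functorial under restriction, together with natural chain maps $\SC(K)\to\cC(K)$. These induce algebra isomorphisms on cohomology, and on cohomology modulo $T^\tau$ for every $\tau$.
\end{lemma}

\begin{proof}
The little discs operad is formal in characteristic zero \cite{Ta}, and its homology contains the commutative operad in degree zero. The operad $C_\infty$ is cofibrant. It therefore maps to the operad of (F1), sending the binary generator to a representative of the product. This makes $\SC(K)$ a $C_\infty$-algebra, and restriction maps are strict morphisms.

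Apply the bar--cobar rectification functor \cite[\S11.4]{LV} over $\Lambda_0$. The result is a commutative dg algebra, torsion-free because it is a sum of summands of tensor powers of $\SC(K)$. Filter it by the number of tensor factors. The first step is $\SC(K)$. By Koszul duality, each higher graded piece is a summand of the product of a tensor power of $\SC(K)$ with a contractible complex over $\CC$. So the inclusion of $\SC(K)$ is a quasi-isomorphism, also modulo $T^\tau$, and it respects products on cohomology. Let $\cC(K)$ be the completion. The statement without truncation follows from the proof of Lemma \ref{lem:nak} below, with $\kappa=0$.
\end{proof}

\subsection{Two lemmas on complete complexes}

A map of $\Lambda_0$-modules is a \emph{$\kappa$-isomorphism} if $T^\kappa$ kills its kernel and cokernel.

\begin{lemma}\label{lem:nak}
Suppose that a chain map between complete complexes induces a $\kappa$-isomorphism on cohomology modulo $T^\tau$, where $2\kappa<\tau$. Then it is a quasi-isomorphism after tensoring with $\Lambda$.
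\end{lemma}

\begin{proof}
A cocycle $x$ in the cone satisfies $T^{2\kappa}x=dy+T^{\tau-2\kappa}(T^{2\kappa}x')$, and $x'$ is again a cocycle. Iterating and summing shows that $T^{2\kappa}x$ is exact.
\end{proof}

\begin{lemma}\label{lem:newton}
Let $R^\circ$ be a complete torsion-free $\Lambda_0$-algebra. Let $(\cL,D)$ be a complete complex of right $R^\circ$-modules, $F$ a finite free graded module, and $\phi:F\to\cL$ an even module map with $D\phi\equiv0$ mod $T^\sigma$. Suppose that $F/T^\tau\to H^*(\cL/T^\tau)$ is a $\kappa$-isomorphism for all $\tau\le\sigma$, where $\kappa<\sigma/8$. Then there are a differential $\partial$ on $F$ and a chain map $f:(F,\partial)\to\cL$ with $\partial\equiv0$ and $f\equiv\phi$ mod $T^{\sigma/2}$.
\end{lemma}

\begin{proof}
Put $\tau=\sigma/2$. Suppose we have module maps $\partial\equiv0$ and $f\equiv\phi$ mod $T^\tau$ with
\[
Df-f\partial=T^sg,\qquad s\ge\sigma.
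\]
We start from $\partial=0$ and $f=\phi$. Applying $D$ gives
\begin{equation}\label{eq:newton}
f\partial^2=-T^s(Dg+g\partial).
\end{equation}
If $T^t$ divides $\partial^2$ and $t\le s$, then $f(T^{-t}\partial^2)$ is exact modulo $T^\tau$, so $T^{t+\tau-\kappa}$ divides $\partial^2$. Hence $T^{s+\tau-\kappa}$ divides $\partial^2$, and \eqref{eq:newton} gives $Dg\equiv0$ mod $T^{\tau-\kappa}$. Working on a basis of $F$, we find module maps $a$ and $b$ with
\[
T^\kappa g\equiv fa+Db \mod T^{\tau-\kappa}.
\]
Replace $\partial$ by $\partial+T^{s-\kappa}a$ and $f$ by $f-T^{s-\kappa}b$. The new error $Df-f\partial$ is divisible by $T^{s+\tau-2\kappa}$. The process converges, and in the limit $Df=f\partial$ and $\partial^2=0$.
\end{proof}

\section{Floer theory at low energy}\label{sec:low}

\subsection{Setting up Floer theory}

Translate $\mu$ so that the point of interest is $0$. Put $N=\mu^{-1}(0)$ and $X=N/\TT^k$. By the equivariant coisotropic neighbourhood theorem we may shrink $U$ so that
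\[
U=N\times\{|p|<5r\},\qquad \omega=\pi^*\omega_X+d\langle p,\vartheta\rangle,\qquad \mu=p.
\]
Here $\vartheta$ is a connection on $N$ and $\pi:U\to X$ is the projection. For small $r$, fix a tame almost complex structure $J_0$ on $M$ of the following form on $U$: it is lifted from $X$ on $\ker\vartheta\cap\ker d\mu$, and it is standard on the fibres $\TT^k\times\{|p|<5r\}$ of $\pi$. Thus $J_0|_U$ is invariant and $\pi$ is holomorphic.

We use two \emph{collars}, $\{r\le|\mu|\le2r\}$ and $\{3r\le|\mu|\le4r\}$. Let $h_0(p)=\epsilon_0|p|^2$ with $\epsilon_0>0$ small. A Hamiltonian has \emph{type} $(j,a)\in\{1,\dots,n+1\}\times\ZZ^k$ on a collar if it equals
\[
j\,h_0(\mu)+\langle a,\mu\rangle+\text{constant}
\]
there. It then has no one-periodic orbits in the collar. All almost complex structures will be small perturbations of $J_0$ that equal $J_0$ on the collar in use.

On the cylinder put $\alpha_1=dt$. On the pair of pants fix closed one-forms $\alpha_1,\alpha_2$, where $\alpha_i$ equals $dt$ on the $i$th input and on the output, and vanishes on the other input.

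\begin{lemma}\label{lem:cross}
There is $\hbar>0$ with the following property. Consider a Floer equation on a cylinder or pair of pants $\Sigma$. Suppose that over a collar its almost complex structure is $J_0$, and its Hamiltonian term is
\[
\sum_i\bigl(j_ih_0(\mu)+\langle a_i,\mu\rangle\bigr)\alpha_i,\qquad j_i\geq1,\quad \sum_i j_i\le n+1,
\]
plus a one-form on $\Sigma$. Then no solution of energy at most $\hbar$ meets the middle hypersurface of the collar.
\end{lemma}

\begin{proof}
The $\alpha_i$ have integral periods, so $\sum a_i\alpha_i$ integrates to a map $\Sigma\to\TT^k$. Over the collar, acting by the inverse of this map removes the $a_i$ and preserves $J_0$ and the energy. Only finitely many equations remain, and the claim is the crossing energy estimate of Usher and Hein \cite{Us,He}. We recall the argument.

View the graph of a solution $u$ as a holomorphic curve. Suppose that $|\mu\circ u|$ moves across a tenth of the collar over a disc of small radius $\varrho$. The monotonicity inequality, applied in about $1/\varrho$ disjoint balls, gives the graph area at least $c\varrho$. The domain accounts for only $O(\varrho^2)$ of this area. Fixing $\varrho$ small gives a lower bound on the energy.

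So a solution of small energy maps the $\varrho$-disc about any point lying over the central half of the collar into the collar. There the mean value inequality makes $du$ uniformly close to the Hamiltonian term, which is tangent to the levels of $\mu$. If $u$ meets the middle hypersurface, this estimate propagates over a bounded distance in $\Sigma$, to a whole circle in a cylindrical region. That circle is an approximate closed orbit of some $jh_0(\mu)$ in the collar. This is impossible when the energy is small enough.
\end{proof}

Decrease $\hbar$ so that it lies below the sphere bubbling threshold in $M$. Decrease it further so that a curve of energy at most $\hbar$ in $U$ projects to a curve whose area is less than that of any non-constant holomorphic sphere in $X$. For the rest of this section, coefficients are in $\Lambda_0/T^\tau$ with $\tau\le\hbar$.

Let $g:\RR^k\to(-\infty,\infty]$ be lower semicontinuous and infinite for $|p|\ge r/2$. Extend $g\circ\mu$ by $\infty$ outside $U$, and put
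\[
HF_\tau(g)=\varinjlim_{H<g\circ\mu}HF^*(H;\Lambda_0/T^\tau).
\]
Let $\chi_Q$ be the function equal to $0$ on a box $Q$ and to $\infty$ elsewhere. Writing $\cC(Q)$ for $\cC(\mu^{-1}(Q))$, we have $HF_\tau(\chi_Q)=H^*(\cC(Q)/T^\tau)$.

Hamiltonians of any fixed type on a collar are cofinal. For these, Lemma \ref{lem:cross} splits the Floer complexes and continuation maps into an \emph{inner} and an \emph{outer} summand. We can always raise $H$ by the constant $\tau$ on and outside the collar. The continuation map on the outer summand is then $T^\tau=0$. Hence $HF_\tau(g)$ is the colimit of the inner summands, which depend only on data on $U$.

Let $h$ be a smooth function of $p$ such that $h\circ\mu$ has some type. Write $HF^{in}_\tau(h)$ for the colimit of the inner cohomologies over all $H<h\circ\mu$ of that type. It can be computed using arbitrarily small perturbations of $h\circ\mu$, and
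\[
HF_\tau(g)=\varinjlim_{h\le g}HF^{in}_\tau(h).
\]

\subsection{Winding numbers and rotations}

\begin{lemma}\label{lem:rot}
\begin{enumerate}
\item There is a decomposition $HF_\tau(g)=\bigoplus_{a\in\ZZ^k}HF_\tau(g)_a$ by winding number, preserved by continuation maps. The same holds for $HF_\tau^{in}(h)$.
\item For $\ell(p)=c+\langle b,p\rangle$ with $c\in\RR$ and $b\in\ZZ^k$, there are even isomorphisms
\[
\mathcal S_\ell:HF_\tau(g)_a\to HF_\tau(g+\ell)_{a+b}.
\]
They commute with continuation maps and satisfy $\mathcal S_\ell\mathcal S_{\ell'}=\mathcal S_{\ell+\ell'}$. For a constant $c\ge0$, the continuation map from $g$ to $g+c$ is $T^c\mathcal S_c$.
\item The products $HF_\tau(g_1)\otimes HF_\tau(g_2)\to HF_\tau(g_1+g_2)$ commute with continuation maps and satisfy $\mathcal S_\ell(x\cdot y)=\mathcal S_\ell(x)\cdot y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A one-periodic orbit of $h\circ\mu$ lies in a torus orbit, over a point where $\nabla h\in\ZZ^k$. This vector is its winding number. Let $h_s$ be a monotone homotopy of fixed type, possibly constant. We claim:
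\begin{quote}
$(*)$ For data sufficiently close to $(h_s\circ\mu,J_0)$, and any inner solution $u$ of energy at most $\hbar$, all the loops $\pi(u(s,\cdot))$ are short.
\end{quote}
Suppose not. There is no bubbling, so after translation in $s$ a sequence of counterexamples converges locally to a solution of an unperturbed equation, with non-constant projection. The Hamiltonian vector fields are tangent to the fibres of $\pi$, so this projection is holomorphic. It extends to a sphere, contradicting the choice of $\hbar$.

A loop with short projection has a class in $\pi_1(\TT^k)$, and by $(*)$ this class is constant along $u$. This proves (1).

(2) Let $\psi_t$ be the loop of symplectomorphisms of $U$ generated by $\ell\circ\mu$. As in \cite{Se}, the map $u(s,t)\mapsto\psi_t(u(s,t))$ identifies the inner complex of $(H_t,J_t)$ with that of $(\ell\circ\mu+H_t\circ\psi_t^{-1},(\psi_t)_*J_t)$. It preserves topological energy and identifies orientation lines. It changes the type $(j,a)$ to $(j,a+b)$, and the condition $H<g\circ\mu$ to $H<(g+\ell)\circ\mu$. The stated properties follow.

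(3) For $h_{out}>h_1+h_2$, use a small perturbation of the Hamiltonian term
\[
h_1(\mu)\,\alpha_1+h_2(\mu)\,\alpha_2+(h_{out}-h_1-h_2)(\mu)\,\beta\,dt,
\]
where $\beta$ is a cut-off function increasing from $0$ to $1$ along the output end. Functions of $\mu$ Poisson commute, so the monotone data of this kind form a convex set. The usual homotopy argument shows that the product is well defined and commutes with continuation maps. For $h_1=h_2$ it is the product of (F1). Adding $\ell$ to $h_1$ and $h_{out}$ changes the equation by the action of the map $\Sigma\to\TT^k$ that integrates $b\,\alpha_1$. By Lemma \ref{lem:cross}, the solutions being counted stay in $U$, where this action is defined. This gives the formula.

Finally, none of the constructions depends on the type or on the collar. For any two types, the Hamiltonians that have the first type on one collar and the second type on the other are cofinal. For such a Hamiltonian the smaller inner complex is a summand of the larger one, and the constructions agree on it.
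\end{proof}

Let $\cO^\circ(Q)\subset\cO(Q)$ be the completed span of the monomials $T^cz^b$ for which $\ell(p)=c+\langle b,p\rangle$ is non-negative on $Q$. Let such a monomial act by
\[
HF_\tau(\chi_Q)\longrightarrow HF_\tau(\chi_Q+\ell)\xrightarrow{\ \mathcal S_{-\ell}\ }HF_\tau(\chi_Q).
\]
By Lemma \ref{lem:rot}, $HF_\tau(\chi_Q)$ becomes an $\cO^\circ(Q)$-module. The product is bilinear, and restriction maps are module maps.

\subsection{Computing the truncated cohomology}

Let $P=[-\delta,\delta]^k$. We call a map a \emph{near-isomorphism} if it is a $C\delta$-isomorphism, where $C$ depends only on $n$. If two of $f$, $f'$ and $f'f$ are near-isomorphisms, so is the third. The constant $C$ will increase only finitely many times, and we take $\delta$ so small that $C\delta$ is much less than $\hbar$. This is possible because $\hbar$ does not depend on $\delta$.

Let $e\in\cC(P)$ be the cocycle of (F2), representing $T^\delta$ times the unit. Put $A=H^*(N;\CC)$.

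\begin{prop}\label{prop:low}
There is a linear map $A\to HF_\hbar(\chi_P)_0$ such that, for all boxes $Q\subset P$ and all $\tau\le\hbar$, the induced map
\[
A\otimes\cO^\circ(Q)/T^\tau\longrightarrow HF_\tau(\chi_Q)
\]
is a near-isomorphism. If $N$ is a Lagrangian torus, so that $A=\ext[\xi_1,\dots,\xi_n]$, we may assume that $1$ maps to $[e]$ and that each other monomial maps to the product of the images of its factors.
\end{prop}

\begin{proof}
For $v\in P$ put $h_v(p)=\epsilon_0|p-\beta(p)v|^2$, where the cut-off function $\beta$ is $1$ for $|p|\le r/4$ and $0$ for $|p|\ge r/2$. For small $\epsilon_0$ and $\delta$, the function $h_v$ is $C^2$-small and strictly increasing along rays from $v$. Moreover $|h_v-h_0|\le\delta$ everywhere, and $0\le h_v\le\delta$ on $P$.

\emph{Step 1.} Let $q\ge0$ be smooth, zero near $v$, non-decreasing along rays from $v$, and constant for $|p|\ge r/2$. We claim that
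\begin{equation}\label{eq:iso}
HF^{in}_\tau(h_v)_0\longrightarrow HF^{in}_\tau(h_v+q)_0
\end{equation}
is an isomorphism.

Both functions have $v$ as their only critical point, so in both cases the orbits of winding number zero are the points of $\mu^{-1}(v)$. Near this level, perturb both Hamiltonians by $\epsilon f$, where $f$ is a Morse function on $N$. By $(*)$, a Floer or continuation cylinder of energy at most $\hbar$ between the resulting critical points is null-homotopic as a sphere. Its energy is therefore $O(\epsilon)$. For small $\epsilon$, the argument of Lemma \ref{lem:cross} confines it to a neighbourhood of $\mu^{-1}(v)$ on which $q=0$. There the two equations agree and the continuation equation is translation invariant. So the continuation map is the identity.

\emph{Step 2.} Let $Q\subset P$ be a box, and let $\ell$ be an affine function with $\min_Q\ell=0$, attained at $v$. Put $g=\chi_Q+\ell$. This function is an increasing limit of functions $q$ as in Step 1. Hence the lower arrow in the commutative square
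\[
\begin{array}{ccc}
HF^{in}_\tau(h_0-\delta)_0&\longrightarrow&HF_\tau(g)_0\\
\downarrow&&\downarrow\\
HF^{in}_\tau(h_v)_0&\longrightarrow&HF_\tau(g+h_v)_0
\end{array}
\]
is an isomorphism. We have $h_0-\delta\le h_v\le h_0+\delta$ and $g\le g+h_v\le g+\delta$. Since raising a function by a constant $c$ induces $T^c$ times an isomorphism, the vertical arrows are near-isomorphisms. So the upper arrow is a near-isomorphism, uniformly in $Q$ and $\ell$. It factors through the case $g=\chi_P$. Therefore
\begin{equation}\label{eq:near}
HF_\tau(\chi_P)_0\longrightarrow HF_\tau(\chi_Q+\ell)_0
\end{equation}
is a near-isomorphism as well.

\emph{Step 3.} The inner complex of a small Morse perturbation of $(h_0-\delta)\circ\mu$ is its Morse complex \cite{HS}, weighted by differences of critical values. The unweighted complex computes $H^*(N)$. Rescale the generators by small powers of $T$ and choose representing cocycles. Together with Step 2, this gives near-isomorphisms
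\begin{equation}\label{eq:A}
A\otimes\Lambda_0/T^\tau\longrightarrow HF_\tau(\chi_P)_0,
\end{equation}
compatible as $\tau$ varies. The module $\cO^\circ(Q)/T^\tau$ is free, with one generator $T^cz^b$ for each $b\in\ZZ^k$, normalized by $\min_Q(c+\langle b,p\rangle)=0$. By \eqref{eq:near} and \eqref{eq:A}, this generator maps $A\otimes\Lambda_0/T^\tau$ near-isomorphically to $HF_\tau(\chi_Q)_{-b}$. Summing over $b$ proves the first assertion.

If $N$ is a Lagrangian torus, the inner complexes are $\ZZ$-graded. Steps 1 and 2 apply equally to $j(h_0-\delta)$ for $j\le n$. For these $C^2$-small Hamiltonians the inner product is the cup product \cite{PSS}, with weights $T^{O(\delta)}$. So the products of $j$ distinct classes $\xi_i$ map near-isomorphically to the degree $j$ part of $HF_\tau(\chi_P)_0$. The same holds for $[e]$ in degree zero. We may use these classes in \eqref{eq:A}.
\end{proof}

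\section{A tropicality theorem}\label{sec:trop}

\subsection{A complex over the Weyl algebra}

Choose even elements $\zeta_1,\dots,\zeta_k\in\cC(P)$ that are cocycles modulo $T^\hbar$ and represent $(T^\delta z_i)\cdot[e]$. Multiplication by $\zeta_i$ acts on every $HF_\tau(\chi_Q)$ as $T^{2\delta}z_i$. Put
\[
\theta_i=d\zeta_i\in T^\hbar\,\cC(P),\qquad\sigma=\hbar/4.
\]

Consider the $\Lambda$-algebra generated by commuting invertible elements $u_1,\dots,u_k$ and commuting elements $y_1,\dots,y_k$, subject to
\[
y_iu_j-u_jy_i=\begin{cases}T^\sigma&i=j\\0&i\neq j.\end{cases}
\]
It has the basis $u^ay^b$. For $w=(p,s)\in\RR^k\times\RR$, put
\[
\val_w(T^cu^ay^b)=c+\langle a,p\rangle+s|b|,
\]
and extend to sums by taking the minimum. For a box $\Omega=Q\times I\subset[-\delta,\delta]^{k+1}$, put $\val_\Omega=\min_{w\in\Omega}\val_w$. Each use of the commutation relation raises $\val_w$ by at least $\sigma-2\delta$. So the completion $R(\Omega)$ with respect to $\val_\Omega$ is a Banach algebra.

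We identify the left module $R(\Omega)/\sum_iR(\Omega)y_i$ with $\cO(Q)$, written in the variables $u$. On it $y_i$ acts as $T^\sigma\partial/\partial u_i$.

Let $E$ be either $R(\Omega)$ or $\cO(Q)$, and let $E^\circ$ be the set of its elements of non-negative valuation. For a box $Q'$ with $Q\subset Q'\subset P$, define
\begin{equation}\label{eq:L}
\begin{gathered}
\cL(Q',E)=\cC(Q')\,\widehat\otimes\,E^\circ\otimes\ext[\varepsilon_1,\dots,\varepsilon_k],\\
D=d+T^{-\sigma-2\delta}\sum_i\theta_i\,y_i+\sum_i\bigl(\zeta_i-T^{2\delta}u_i\bigr)\frac{\partial}{\partial\varepsilon_i}.
\end{gathered}
\end{equation}
All elements act by left multiplication. The middle term is divisible by $T^\sigma$.

We check that $D^2=0$. Since $\cC(Q')$ is strictly commutative, each of the three terms squares to zero. The first two anticommute. The anticommutator of the first and third is $\sum\theta_i\,\partial/\partial\varepsilon_i$. By the commutation relation, the anticommutator of the second and third is the negative of this.

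Lift the map of Proposition \ref{prop:low} to a linear map $A\to\cC(P)$. This gives $\phi:A\otimes E^\circ\to\cL(Q',E)$ with $D\phi\equiv0$ mod $T^\sigma$.

\begin{lemma}\label{lem:koszul}
For $\tau\le\sigma$, the map $\phi$ induces a near-isomorphism on cohomology modulo $T^\tau$. So does the chain map $\cC(Q)\to\cL(Q,\cO(Q))$, $x\mapsto x\otimes1$.
\end{lemma}

\begin{proof}
Modulo $T^\tau$ the middle term of $D$ vanishes. Filter by degree in $\varepsilon$. The first page of the spectral sequence is the Koszul complex of the operators $T^{2\delta}(z_i-u_i)$ on $HF_\tau(\chi_{Q'})\otimes E^\circ$. By Proposition \ref{prop:low}, up to near-isomorphism we may replace this module by $A\otimes\cO^\circ(Q')\otimes E^\circ/T^\tau$.

Since $Q\subset Q'$, the substitution $z=u$ is defined. It retracts the Koszul complex onto $A\otimes E^\circ/T^\tau$. Over $\Lambda$, this retraction is homotopic to the identity. The standard homotopy is $T^{-2\delta}$ times a sum of partial substitutions composed with the divided differences
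\[
z_i^m\longmapsto\frac{z_i^m-u_i^m}{z_i-u_i}.
\]
Each monomial on the right has total degree $m-1$, and its two exponents do not have opposite signs. So a divided difference lowers valuations by at most $\delta$. Thus $T^{3\delta}$ times the homotopy is defined over $\Lambda_0$, and the retraction is a near-isomorphism on cohomology modulo $T^\tau$.

Both maps in the statement correspond to sections of this retraction. They are therefore near-isomorphisms on the second page. The filtration has $k+1$ steps, so they are near-isomorphisms on cohomology.
\end{proof}

Put $R=R([-\delta,\delta]^{k+1})$. Then $\cL(P,R)$ is a complex of right $R^\circ$-modules. Lemmas \ref{lem:newton} and \ref{lem:koszul} give a differential $\partial$ on $A\otimes R^\circ$ and a chain map $f:A\otimes R^\circ\to\cL(P,R)$. Let $F=(A\otimes R,\partial)$. This is a complex of free $R$-modules of finite rank.

\begin{prop}\label{prop:finite}
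For $w=(p,s)\in[-\delta,\delta]^{k+1}$, the complex $F\otimes_RR(w)$ is acyclic if and only if $p\notin S$.
\end{prop}

\begin{proof}
For $E=R(w)$ or $E=\cO(p)$, the map $f$ and restriction give a chain map $A\otimes E^\circ\to\cL(p,E)$. It agrees with $\phi$ modulo $T^{\sigma/2}$. By Lemmas \ref{lem:koszul} and \ref{lem:nak}, we obtain quasi-isomorphisms
\[
F\otimes_RR(w)\simeq\cL(p,R(w))\otimes\Lambda,\qquad
F\otimes_R\cO(p)\simeq\cL(p,\cO(p))\otimes\Lambda\simeq\cC(p)\otimes\Lambda.
\]

Right multiplication by the $y_i$ gives a finite Koszul resolution of $\cO(p)$ by free $R(w)$-modules. So if $F\otimes_RR(w)$ is acyclic, then $F\otimes_R\cO(p)$ is acyclic, and $p\notin S$.

Conversely, multiplication by $e$ is a chain endomorphism of $\cL(p,R(w))$. It acts as $T^\delta$ on the first page of the spectral sequence above. By Lemma \ref{lem:nak} it is a quasi-isomorphism over $\Lambda$. If $p\notin S$, then $e=dx$ for some $x\in\cC(p)\otimes\Lambda$, and multiplication by $x$ is a null-homotopy of this endomorphism. Hence the complex is acyclic over $\Lambda$.
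\end{proof}

The criterion in Proposition \ref{prop:finite} does not involve $s$. This will be the source of the balancing condition.

\subsection{The support of a finite complex}

Let $\bar R=\CC[u_1^{\pm1},\dots,u_k^{\pm1},y_1,\dots,y_k]$, a commutative ring. The function $\val_w$ is defined on $\bar R$ for every $w\in\RR^{k+1}$.

\begin{prop}\label{prop:support}
Let $F$ be a complex of free $R$-modules of finite rank. There is an ideal $\mathcal I\subset\bar R$ such that, for all sufficiently small $w$, the complex $F\otimes_RR(w)$ is acyclic if and only if
\begin{equation}\label{eq:cond}
\val_w(f-1)>0\quad\text{for some }f\in\mathcal I.
\end{equation}
\end{prop}

\begin{proof}
Let $R^\dagger$ be the union over small $\epsilon>0$ of the rings $R([-\epsilon,\epsilon]^{k+1})$. The valuation of such a ring is
\[
\val_\epsilon(T^cu^ay^b)=c-\epsilon\deg(u^ay^b),\qquad \deg(u^ay^b)=\sum|a_i|+|b|.
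\]
An element $x\in R^\dagger$ is a series $\sum_cT^cx_c$ with $x_c\in\bar R$ and exponents tending to infinity. If $\val_0(x)\ge0$, write $\bar x$ for the coefficient of $T^0$. This reduction is multiplicative.

Let $\Phi$ be a matrix over $R^\dagger$ with $\val_0(\Phi)\ge0$, and write $\bar\Phi\cdot x$ for the commutative product. There is $\eta>0$ such that
\begin{equation}\label{eq:eta}
\val_\Omega(\Phi x-\bar\Phi\cdot x)\ge\val_\Omega(x)+\eta
\end{equation}
for all boxes $\Omega$ close enough to $0$. Indeed, $\Phi-\bar\Phi$ has positive $\val_0$, and commutators carry the factor $T^\sigma$. In this proof, $C$ denotes constants that depend on the matrices involved but not on $w$ or $\epsilon$.

\emph{Step 1: division.} Call $\Phi$ \emph{strict} if every $x\in\im\Phi$ has a preimage $x'$ with $\val_0(x')\ge\val_0(x)$. We show that every right submodule $G\subset(R^\dagger)^m$ is the image of a strict matrix. The argument is modelled on Fulton's for weakly complete algebras \cite{Ful}.

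The reductions of the elements of $G$ with $\val_0\geq0$ form a submodule $\bar G\subset\bar R^m$. Choose $\Phi$ with columns in $G$ and $\im\bar\Phi=\bar G$. Present $\bar R$ as a quotient of $\CC[u,u',y]$, with $u_i'\mapsto u_i^{-1}$. Gr\"obner division for a degree-compatible order gives linear maps $\mathsf q$ and $\mathsf r$ with
\[
x=\bar\Phi\cdot\mathsf q(x)+\mathsf r(x),\qquad x\in\bar R^m.
\]
They raise degree by at most $C$, and $\mathsf r$ takes values in a fixed complement of $\bar G$. Extend them coefficientwise.

By \eqref{eq:eta}, the operator $\Theta(x)=\bar\Phi\cdot\mathsf q(x)-\Phi\,\mathsf q(x)$ raises $\val_\epsilon$ by at least $\eta-C\epsilon$, which is positive for small $\epsilon$. It does not lower $\val_0$. So $\tilde x=\sum_{j\geq0}\Theta^j(x)$ lies in $(R^\dagger)^m$, and
\[
x=\Phi\,\mathsf q(\tilde x)+\mathsf r(\tilde x).
\]
If $x\in G$, then $\mathsf r(\tilde x)\in G$. Its leading coefficient would lie both in $\bar G$ and in the complement, so $\mathsf r(\tilde x)=0$. Thus $\Phi$ is strict with image $G$.

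If $\Phi$ is strict, every $a\in\ker\bar\Phi$ lifts to $\ker\Phi$, because $\Phi a=\Phi a'$ for some $a'$ with $\val_0(a')>0$. Applying the construction to $\ker\Phi$ gives a matrix $\Psi$ with
\begin{equation}\label{eq:Psi}
\im\Psi=\ker\Phi,\qquad\im\bar\Psi=\ker\bar\Phi.
\end{equation}

\emph{Step 2: a commutative estimate.} For a matrix $\bar\Phi$ over $\bar R$ and any $w$, each $x\in\im\bar\Phi$ has a preimage $x'$ with
\begin{equation}\label{eq:groebner}
\val_w(x')\ge\val_w(x)-C|w|.
\end{equation}
To see this, take the preimage of $\im\bar\Phi$ in $\CC[u,u',y]^m$, homogenize it, and choose a finite universal Gr\"obner basis \cite[Ch.~1]{St}. On homogeneous elements, the order given by $-\val_w$ is refined by a term order. Division therefore writes $x=\sum g_ja_j$ with $\val_w(a_j)\ge\val_w(x)-C|w|$, where the $g_j\in\im\bar\Phi$ form a fixed finite set. Fixing a preimage of each $g_j$ gives \eqref{eq:groebner}.

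The estimate extends coefficientwise to finite sums $\sum T^cx_c$, and then to the completion with respect to $\val_w$. It also shows that exact sequences of finite free $\bar R$-modules remain exact in this completion.

\emph{Step 3: nearby weights.} Let $\Phi$ be strict and let $\Psi$ be as in \eqref{eq:Psi}. We claim that for small $w$, every vector $x$ over $R(w)$ can be written as
\begin{equation}\label{eq:split}
x=\Psi x_2+x_1,\qquad\val_w(x_1)\ge\val_w(\Phi x)-C|w|.
\end{equation}
By Step 2, choose $x'$ with $\bar\Phi\cdot x'=\bar\Phi\cdot x$ and $\val_w(x')\ge\val_w(\bar\Phi\cdot x)-C|w|$. Then choose $x''$ with $\bar\Psi\cdot x''=x-x'$ and $\val_w(x'')\ge\val_w(x)-C|w|$. By \eqref{eq:eta},
\[
\val_w(x-\Psi x'')\ge\min\bigl\{\val_w(\Phi x),\ \val_w(x)+\eta\bigr\}-C|w|.
\]
Replacing $x$ by $x-\Psi x''$ does not change $\Phi x$. If $C|w|<\eta/2$, iteration gives \eqref{eq:split}. The iteration stops if $\Phi x\ne0$, and it converges with $x_1=0$ if $\Phi x=0$. In particular $\ker\Phi=\im\Psi$ over $R(w)$.

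It follows that any exact sequence $G_2\to G_1\xrightarrow{\Xi}G_0$ of finite free $R^\dagger$-modules stays exact over $R(w)$ for small $w$. Indeed, choose a strict $\Phi$ with the same image as $\Xi$, and write $\Xi=\Phi B$ and $\Phi=\Xi B'$. Over $R(w)$, the kernel of $\Xi$ is generated by the columns of $B'\Psi$ and of $1-B'B$. These columns come from $G_2$ already over $R^\dagger$.

\emph{Step 4: surjectivity.} Let $\Phi$ be strict, and let $\mathcal I$ be the annihilator of $\coker\bar\Phi$. We claim that for small $w$, the matrix $\Phi$ is surjective over $R(w)$ if and only if \eqref{eq:cond} holds.

Suppose \eqref{eq:cond} holds. By \eqref{eq:groebner} there is a matrix $B$ over $\bar R$ with $\bar\Phi\cdot B=f\cdot1$ and $\val_w(B)\ge-C|w|$. By \eqref{eq:eta}, $\val_w(\Phi B-1)>0$. So $\Phi B$ is invertible.

Suppose instead that $\Phi B=1$ over $R(w)$. By \eqref{eq:split} we may assume $\val_w(B)\ge-C|w|$. Then $\val_w(\bar\Phi\cdot B-1)>0$. This remains true if we replace $B$ by its coefficient of $T^0$ and discard the terms of large valuation. Now $B$ has entries in $\bar R$, and $f=\det(\bar\Phi\cdot B)$ satisfies \eqref{eq:cond}.

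\emph{Step 5: conclusion.} Extend scalars in $F$ to $R^\dagger$. By Step 1 there are a matrix $\Gamma$ with image $\ker\partial$ and a strict matrix $\Phi$ with image $\Gamma^{-1}(\im\partial)$. The latter module is the projection of the kernel of the matrix $(\Gamma,-\partial)$ to its first factor. By Step 3, both descriptions remain true over $R(w)$ for small $w$. Hence $H^*(F\otimes_RR(w))$ is the cokernel of $\Phi$ over $R(w)$, and Step 4 finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\mathcal I$ be the ideal that Proposition \ref{prop:support} attaches to the complex $F$ of Proposition \ref{prop:finite}. For small $w=(p,s)$, condition \eqref{eq:cond} holds if and only if $p\notin S$. In particular it does not depend on $s$. The condition is invariant under positive rescaling of $w$, so it is independent of $s$ on all of $\RR^{k+1}$.

Let $\mathcal I_0\subset\CC[u^{\pm1}]$ be the image of $\mathcal I$ under $y\mapsto0$, and let $Y\subset(\CC^*)^k$ be its zero set. By the fundamental theorem of tropical geometry \cite[\S3.2]{MS}, $p\notin\trop(Y)$ if and only if $\val_p(f_0-1)>0$ for some $f_0\in\mathcal I_0$.

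If $f$ satisfies \eqref{eq:cond} at $(p,s)$, then $f|_{y=0}$ is such an $f_0$. Conversely, any lift of such an $f_0$ to $\mathcal I$ satisfies \eqref{eq:cond} at $(p,s)$ for large $s$, so \eqref{eq:cond} holds for all $s$. Hence $S=\trop(Y)$ near $0$.

Now let $K\subset\Delta$ be compact. If $K$ meets $S$, then $\SH(\mu^{-1}(K))\ne0$ because restriction is unital. If not, then by (F3) each point of $K$ has a compact neighbourhood with non-heavy preimage. Finitely many of these cover $K$, and their preimages Poisson commute. By (F3) their union is not heavy, so $\SH(\mu^{-1}(K))=0$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The tropicalization of an irreducible subvariety of $(\CC^*)^k$ of dimension $j$ is a balanced rational fan of pure dimension $j$; see \cite{BG} and \cite[\S3.3]{MS}. This gives (1).

Near each point, $S$ is therefore either everything or of dimension less than $k$. Both alternatives are open conditions. This gives (2) and (4).

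For (3), let $p$ be a point of a compact component at maximal distance from the origin. The function $\langle p,\cdot\rangle$ has a strict maximum on the component at $p$. On a balanced fan of positive dimension, no linear function has a strict maximum at the vertex. So $p$ is isolated.
\end{proof}

\section{Computations for Lagrangian tori}\label{sec:tori}

In this section $k=n$ and $N=L$ is a Lagrangian torus.

\subsection{Proof of Theorem \ref{thm:normal}}

For $E=\cO(Q)$ the differential \eqref{eq:L} is a derivation, with $Du_i=T^{-2\delta}\theta_i$. So $\cL(Q,\cO(Q))$ is a commutative dg algebra. We make it unital by inverting $e$:
\[
\widetilde\cL(Q)=\bigl(\Lambda_0\oplus\cC(Q)\bigr)\,\widehat\otimes\,\cO^\circ(Q)\langle t\rangle\otimes\ext[\varepsilon_0,\dots,\varepsilon_n],\qquad Dt=0,\quad D\varepsilon_0=te-T^\delta.
\]
Here $\langle t\rangle$ denotes completed polynomials in an even variable.

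Work modulo $T^\tau$ with $\tau\le\sigma$. The operator $te-T^\delta$ acts as $-T^\delta$ on the quotient coming from the summand $\Lambda_0$. On the part coming from $\cC(Q)$, it acts as $T^\delta(t-1)$ on the first page of the spectral sequence of Lemma \ref{lem:koszul}. Hence $\cL(Q,\cO(Q))\to\widetilde\cL(Q)$ is a near-isomorphism on cohomology modulo $T^\tau$, and the classes of $e$ and $T^\delta\cdot1$ agree up to $T^{C\delta}$-torsion. By Lemmas \ref{lem:koszul} and \ref{lem:nak}, the algebra map $\cC(Q)\to\widetilde\cL(Q)$ is a quasi-isomorphism over $\Lambda$.

Put $G(Q)=\cO^\circ(Q)\otimes\ext[\xi_1,\dots,\xi_n]$. Sending $u_i$ to $u_i$, and $\xi_i$ to its chosen lift in $\cC(P)$, defines unital algebra maps $\phi:G(Q)\to\widetilde\cL(Q)$ with $D\phi\equiv0$ mod $T^\sigma$. By Lemma \ref{lem:koszul} and the last assertion of Proposition \ref{prop:low}, they are near-isomorphisms on cohomology modulo $T^\tau$ for $\tau\le\sigma$.

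Take $Q=P$ and run the iteration of Lemma \ref{lem:newton}, now with $f$ an algebra map and $\partial$ a derivation. The error $Df-f\partial=T^sg$ is then a derivation along $f$. The proof that $Dg\equiv0$ mod $T^{\tau-\kappa}$ is unchanged. Choose $a$ and $b$ on the generators $T^\delta u_i$ and $\xi_i$ only. Correct $\partial$ and $f$ on these generators as before, and extend them as a derivation and an algebra map.

The inverse of $T^\delta u_i$ has valuation $-2\delta$. So extending a correction, or an estimate for the error, from the generators to all of $G(P)$ costs at most $T^{2\delta}$. Each step thus raises $s$ by at least $\sigma/2-2\kappa-4\delta>0$. In the limit we obtain a derivation $\partial$ with $\partial^2=0$ and a dg algebra map $f:(G(P),\partial)\to\widetilde\cL(P)$.

The elements $u_i^{-1}\partial u_i$, $\partial\xi_i$, $u_i^{-1}f(u_i)-1$ and $f(\xi_i)-\phi(\xi_i)$ are all divisible by $T^{\sigma/2}$. Hence $\partial$ and $f$ extend to $G(Q)$ for every box $Q\subset P$, and $f\equiv\phi$ mod $T^{\sigma/2}$. By Lemma \ref{lem:nak}, the maps
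\[
(G(Q),\partial)\longrightarrow\widetilde\cL(Q)\longleftarrow\cC(Q)
\]
are quasi-isomorphisms of algebras over $\Lambda$. They commute with restriction, which proves the first assertion.

Evaluation at $\xi=0$ and at a point of $Z\cap\val^{-1}(Q)$ is an algebra map that kills the image of $\partial$. If such a point exists, $1$ is therefore not exact. If there is none, the Nullstellensatz for affinoid algebras gives $g_i\in\cO(Q)$ with $\sum g_if_i=1$. Then $x=\partial(\sum g_i\xi_i)$ differs from $1$ by a nilpotent element, so it is an invertible cocycle. Thus $1=\partial(x^{-1}\sum g_i\xi_i)$, and the cohomology vanishes. \qed

\subsection{Proof of Theorem \ref{thm:monotone}}

Every non-constant holomorphic disc on $L$ leaves the Weinstein neighbourhood. So we may choose a regular almost complex structure that is standard near the closure of $U$. For small $p$, push it forward by a diffeomorphism that is $C^1$-close to the identity and is translation by $p$ near $U$. This is Fukaya's trick \cite{Fuk}. The new structure is tame and standard on $U$. Its discs on $L_p$ correspond to the original discs on $L$, with area changed by the pairing of $p$ with the boundary class. In particular they all have Maslov index at least two. Decrease $\hbar$ below their areas.

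Regard $\cO^\circ(p)$ as the completed group ring of $H_1(L_p;\ZZ)$, using its monomials of valuation zero. Let $CF^*(L_p;\cO^\circ(p))$ be the pearl complex \cite{BC1} with this universal local system. Over $\Lambda$, its fibre at a point $z\in(\Lambda^*)^n$ of valuation $p$ computes $HF^*(L_p,T^{-p}z)$. This fibre is also the pearl complex of the monotone torus $L$ with local system $z$. By \cite[\S3.3]{BC2}, its cohomology is non-zero exactly when $dW(z)=0$. This proves $(2)\Leftrightarrow(3)$.

For $H$ negative on $L_p$, count Floer half-cylinders $u$ with boundary on $L_p$, joined at the boundary point $t=0$ to a pearly trajectory. Weight $u$ by the class of its boundary, and by $T$ raised to the positive number $E(u)-\int_{\partial u}H\,dt$. As in \cite[\S3.2]{Ve1}, this gives chain maps that commute with continuation maps up to homotopy. Monotonicity enters that argument through the positivity of the Maslov and Chern numbers of bubbles, which holds here. Passing to the completed telescope gives a closed--open map
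\[
\mathcal{CO}:\SC(L_p)\longrightarrow CF^*(L_p;\cO^\circ(p)).
\]

We examine $\mathcal{CO}$ modulo $T^\hbar$. There are no discs, so the cohomology of the target is $H^*(L_p)\otimes\cO^\circ(p)/T^\hbar$. The proof of Lemma \ref{lem:cross} applies to half-cylinders, since their boundary stays away from the collar. So after decreasing $\hbar$ once more, the half-cylinders stay in $U$. The class of the boundary is then determined by the winding number of the orbit.

The loop generated by $\langle b,\mu-p\rangle$ preserves $L_p$ and $J_0$, and it is the identity at $t=0$. Rotating by it identifies the part of $\mathcal{CO}$ of any winding number with the part of winding number zero, up to a sign and a monomial of valuation zero.

In winding number zero, the classes in $A$ come from a $C^2$-small perturbation of $(h_0-\delta)\circ\mu$. For such a Hamiltonian the count of half-cylinders induces the restriction map $H^*(U)\to H^*(L_p)$ \cite{Al}, which is an isomorphism. The weights are $T^{O(\delta)}$.

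By Proposition \ref{prop:low}, $\mathcal{CO}$ is therefore a near-isomorphism on cohomology modulo $T^\hbar$. Lemma \ref{lem:nak} gives
\begin{equation}\label{eq:CO}
\SH(L_p)\cong HF^*(L_p;\cO(p)).
\end{equation}

The right side is the cohomology of a finite free complex over the Noetherian ring $\cO(p)$, whose maximal ideals are the points of valuation $p$. If every fibre is acyclic, the complex is acyclic by Nakayama's lemma. If the complex is acyclic, so is every fibre, because each maximal ideal is generated by a regular sequence. This proves $(1)\Leftrightarrow(2)$. Finally, $0\in\trop(\Crit W)$ exactly when $\Crit W$ is non-empty. \qed

\begin{example}
The cubic surface contains a monotone torus whose potential, in suitable coordinates, is
\[
W=\frac{(1+z_1+z_2)^3}{z_1z_2}-6.
\]
The critical locus consists of the point $(1,1)$ and the curve $1+z_1+z_2=0$. Near this torus, the heavy fibres are thus exactly those over a tropical line, a union of three rays. A continuum of non-displaceable tori in the cubic surface was found in \cite[\S24]{FOOO}. The example shows that $S$ can have vertices, and that it can have both positive dimension and positive codimension.
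\end{example}

\section{Closed mirror symmetry predictions}\label{sec:pred}

Mirror symmetry suggests two further statements, which we do not prove.

\begin{conjecture}
Theorem \ref{thm:main} holds without the assumption that the action is free.
\end{conjecture}

Freeness is used only in Section \ref{sec:low}. At a singular level the reduced spaces contain spheres of arbitrarily small area, and the decomposition by winding number fails. One would need a finite model for the truncated theory in place of Proposition \ref{prop:low}.

\begin{conjecture}
In Theorem \ref{thm:normal}, identify $\xi_i$ with the vector field $z_i\,\partial/\partial z_i$. Then $\partial$ can be chosen to be the Schouten bracket with an even analytic polyvector field $W+\pi_2+\pi_4+\cdots$. In particular, $Z=\Crit W$.
\end{conjecture}

This would attach a superpotential to every Lagrangian torus, with the higher terms measuring its obstruction. Our argument uses only the commutative part of the structure in (F1), and a proof of the conjecture should use the bracket as well.

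\end{document}
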